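# Counting rational points on compactifications of homogeneous varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant, for every smooth projective variety over a number field on which a connected reductive group has a dense orbit with connected stabilizers. An example is any smooth equivariant compactification of the variety of matrices with a given separable characteristic polynomial. The main new tool is a non-divergence theorem for algebraic families of lattices modulo powers of a prime, with constants independent of the prime.

## 1. Introduction

Let $X$ be a smooth projective geometrically integral variety over a number field $F$. Suppose that a connected reductive $F$-group $G_0$ acts on $X$ with a dense orbit $U$, that $U(F)\neq\emptyset$, and that the geometric stabilizers of the points of $U$ are connected. We wish to count the points of $U(F)$ of bounded height.

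Fix an adelic metric on $-K_X$. It defines a height $\mathrm{Ht}$ and a Tamagawa measure $\tau_X$ on $X(\mathbb A_F)$ [Pe]. Let $r_X$ be the rank of $\operatorname{Pic}X$, let $\mathrm{Eff}^\vee$ be the dual of the effective cone, and put
$$\alpha(X)=\frac1{(r_X-1)!}\int_{\mathrm{Eff}^\vee}e^{-\langle -K_X,\theta\rangle}d\theta,\qquad \beta(X)=\#H^1(F,\operatorname{Pic}\bar X).$$

**Theorem 1.1.** *For every continuous function $\varphi$ on $X(\mathbb A_F)$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{r_X-1}}\sum_{\substack{x\in U(F)\\ \mathrm{Ht}(x)\le B}}\varphi(x)=\alpha(X)\beta(X)\int_{X(\mathbb A_F)^{\mathrm{Br}}}\varphi\,d\tau_X .$$

For $\varphi=1$ this is Manin's conjecture [FMT] with Peyre's constant.

Let $P$ be a monic polynomial of degree $n$ with distinct roots, and let $V_P$ be the variety of matrices with characteristic polynomial $P$. For irreducible $P$, its integral points were counted by Eskin, Mozes and Shah [EMS]. Shah [Sh] gave a simpler proof and found the constant in general. Centralizers in $\mathrm{GL}_n$ are connected, so we obtain a counterpart for rational points.

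**Corollary 1.2.** *Theorem 1.1 holds for every smooth projective equivariant compactification of $V_P$, or of the conjugacy class of any matrix in $\mathrm M_n(F)$.*

**Remark 1.1.** The stabilizer may be non-reductive and may have characters. The set $U(F)$ may consist of infinitely many orbits, and the boundary need not have normal crossings. We do not treat non-reductive $G_0$ or disconnected stabilizers, and we obtain no error term.

The conjecture was proved for flag varieties in [FMT], for toric varieties in [BT], and for wonderful compactifications of semisimple groups in [STT, GMO]. Gorodnik and Oh [GO] used unipotent flows to treat certain quotients by semisimple subgroups. The closest work is the recent preprint of Takloo-Bighash, Tanimoto and Tschinkel [TTT]. It treats three cases: $U$ a solvable group; $U$ a semisimple group; and $U=G/H$, with $G$ simply connected semisimple, $H$ connected reductive and $[H,H]$ spherical. Theorem 1.1 contains the last two and removes every condition on $H$ except connectedness.

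For isotropic semisimple groups, [TTT] controls the escape of mass with a form of Vojta's height inequality. We use instead the following analogue of the non-divergence theorem of Kleinbock and Margulis [KM].

**Theorem 1.3.** *Let $\mathcal W$ be a smooth variety over a number field $F$. Let $\tau$ be a regular function on it whose zero scheme is smooth and geometrically irreducible, and let $\Psi$ be a matrix of rational functions with $r$ independent columns. After shrinking $\mathcal W$ to an open set that meets $\{\tau=0\}$, and fixing a model, there are $C,c>0$ with the following property.*

*Let $p>C$ and let $F\to\mathbb Q_p$ be an embedding. Give $\mathcal W_p=\{w\in\mathcal W(\mathbb Z_p):\tau(w)=p\}$ the uniform probability measure. Let $\Lambda_w$, $w\in\mathcal W_p$, be Euclidean lattices in one $\mathbb Q$-space $R$ which agree at all places other than $p$. Suppose that, for some fixed identification $R\otimes\mathbb Q_p=\mathbb Q_p^r$,*
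$$\Lambda_w\otimes\mathbb Z_p=\{v:\Psi(w)v\text{ is integral}\}.$$
*Suppose also that for each subspace $0\neq R'\subset R$, some $R'\cap\Lambda_w$ has covolume at least $1$. Then the first minimum satisfies*
$$\Pr\big(\lambda_1(\Lambda_w)<\epsilon\big)\le C\epsilon^c\qquad(\epsilon>0).$$

The point is that $C$ and $c$ do not depend on $p$. The proof, in Appendix A, combines the method of multiplicities [DKSS] on Witt vectors with a zero estimate in the manner of Philippon [Ph].

As in [DRS, EMS, Sh], we first turn the count into an equidistribution problem (Section 2). Section 3 evaluates the count on average, and Section 4 limits the escape of mass. Section 5 proves equidistribution by inserting prime factors, an idea which goes back to Hooley [Ho, KS]. Its outline (convolution modulo a prime power, a Hecke estimate, and successive bounds in the cusp) also appears in [TTT, Part V] for trivial stabilizer. The constant is computed in Section 6.

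## 2. Reduction to a question on an adelic quotient

### 2.1. Universal torsors

By Weil restriction we may take $F=\mathbb Q$ [Lo]. After a central extension of $G_0$ by a torus, we may assume that its derived group is simply connected.

Let $T$ be the torus with character group $\operatorname{Pic}\bar X$. Fix a universal torsor $\mathcal T\to X$ with $\mathcal T(\mathbb A)\ne\emptyset$, and let $Y$ be the preimage of $U$. The variety $\bar{\mathcal T}$ is quasi-affine, with constant units and trivial Picard group [CTS]. Also $\operatorname{Br}\bar{\mathcal T}=\operatorname{Br}\bar X=0$ [HS, Bo2]. Hence $\operatorname{Br}\mathcal T=\operatorname{Br}\mathbb Q$.

The automorphisms of the torsor that cover elements of $G_0$ form a connected reductive group $L$, a central extension of $G_0$ by $T$ [Br]. Its derived group $G$ is simply connected. The variety $Y$ is homogeneous under $L$ with connected stabilizers. For such varieties the Brauer–Manin obstruction is the only obstruction to the Hasse principle [Bo1], so there is a point $\xi_0\in Y(\mathbb Q)$.

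Let $H$ be the stabilizer of $\xi_0$ in $L$. Let $M_\xi$ be the stabilizer of $\xi$ in $G$, and put $M=M_{\xi_0}$. Since $\operatorname{Pic}\bar Y=0$, every character of $\bar H$ extends to $\bar L$. So $M$ is the common kernel of these characters. It is therefore connected and geometrically generated by unipotent elements.

Let $D_a$ be the geometric prime divisors of $\mathcal T$ outside $Y$. The Galois action on the indices defines an étale algebra $E$. Each $D_a$ has an equation $n_a$ with $n_a(l\xi_0)=\chi_a(l)$ for a character $\chi_a$. Together these give maps
$$n:\mathcal T\to\operatorname{Res}_{E/\mathbb Q}\mathbb A^1,\qquad \chi_E:L\to\operatorname{Res}_{E/\mathbb Q}\mathbb G_m .$$
The $n_a$ freely generate the units of $\bar Y$ modulo constants. Hence $\chi_E$ is surjective with the connected kernel $GH$, and the fibres $Y_n$ of $Y$ over $n\in E^\times$ are homogeneous under $G$.

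Fix a nowhere vanishing top form $\omega$ on $\mathcal T$. Then $l^*\omega=\chi_\omega(l)\omega$, where $\chi_\omega|_T=-K_X$.

**Notation.** We write $[L]=L(\mathbb A)/L(\mathbb Q)$, and give $[G]$ volume one. The objects chosen below are finite in number. We let $K$ be a Galois number field over which they are defined and split, and $S\ni\infty$ a finite set of places outside which they have good models. A prime $p\notin S$ is *split* if it splits completely in $K$; we then fix an embedding $K\to\mathbb Q_p$. Put $\mathcal K=\prod_{p\notin S}L(\mathbb Z_p)$.

### 2.2. Counting on a torsor

Let $A$ be the identity component of the real points of the maximal $\mathbb Q$-split central torus of $L$, and let $\mathfrak a$ be its Lie algebra. Define $\deg:L(\mathbb A)\to\mathfrak a$ by $|\chi(l)|=e^{-\langle\chi,\deg l\rangle}$ for all $\mathbb Q$-characters $\chi$. Let $t_\theta\in A$ have degree $\theta$.

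Let $\mathcal C\subset\mathfrak a$ be the cone on which all weights of $A$ in $\bar{\mathbb Q}[\mathcal T]$ are non-negative. We write $\theta\to\infty$ to mean that $|\theta|\to\infty$ while $\theta/|\theta|$ stays in a compact subset of the interior of $\mathcal C$. In that case $\theta_a:=\langle\chi_a,\theta\rangle\asymp|\theta|$. Put
$$\Theta_\Phi(l)=|\chi_\omega(l)|\sum_{\xi\in Y(\mathbb Q)}\Phi(l\xi),\qquad l\in[L].$$

**Theorem 2.1.** *Let $\Phi\in C_c(\mathcal T(\mathbb A))$ and let $l$ range over a compact set. Then $\Theta_\Phi(t_\theta l)$ is bounded for $\theta\in\mathfrak a$, and it tends uniformly to $\int\Phi\,|\omega|$ as $\theta\to\infty$.*

Call $\Phi=\prod\Phi_v$ *admissible* if $0\le\Phi_v\in C_c(Y(\mathbb Q_v))$ for $v\in S$, and $\Phi_p=1_{\mathcal T(\mathbb Z_p)}$ for $p\notin S$. In Section 3 we prove the following.

**Proposition 2.2.** *(a) If $\Phi$ is admissible, then $\int_{[G]}\Theta_\Phi(t_\theta lg)\,dg\to\int\Phi\,|\omega|$ as $\theta\to\infty$, uniformly for $l$ in compact sets.*

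*(b) Let $\Phi_v\ge0$ be arbitrary integrable functions for $v\in S\cup\{p\}$, the other factors being as above. Then, uniformly in $\theta\in\mathfrak a$ and in $p$,*
$$\int_{|\deg l-\theta|\le1}\Theta_\Phi(l)\,dl\ll_S\int\Phi\,|\omega| .$$

Let $\mathcal Y$ be the space of pairs $y=(l,\xi)\in L(\mathbb A)\times Y(\mathbb Q)$ modulo $(l,\xi)\sim(l\gamma^{-1},\gamma\xi)$, $\gamma\in L(\mathbb Q)$. Put $\pi(y)=l\xi$. Let $\mu$ be the measure on $\mathcal Y$ induced by $|\chi_\omega(l)|\,dl$ and counting measure. For admissible $\Phi$ and $0\le\psi\in C_c(\mathfrak a)$, put
$$\mu_\theta=\psi(\deg l-\theta)\,\Phi(\pi(y))\,\mu .$$
By (a) its mass converges, and we normalize the limit to be $1$. "With high probability" means outside a set of mass $o(1)$.

Let $G_i$ be the $\mathbb Q$-simple factors of $G$, and put $\phi^{G_i}(l)=\int_{[G_i]}\phi(lg)\,dg$.

**Theorem 2.3.** *Let $\phi$ be a bounded, left uniformly continuous, $\mathcal K$-invariant function on $A\backslash[L]$. Then $\int(\phi-\phi^{G_i})\,d\mu_\theta\to0$ for each $i$.*

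*Proof of Theorem 2.1.* Let $\Phi$ be admissible. Apply Theorem 2.3 to each factor in turn, and then Proposition 2.2(a). This shows that $l\mapsto\Theta_\Phi(t_\theta l)$ converges weakly to the constant $\int\Phi\,|\omega|$.

There are admissible $\Phi^\pm$, with integrals as close as we wish, such that $\Phi^-(ux)\le\Phi(x)\le\Phi^+(ux)$ for all $u$ near $1$. Averaging over $u$ gives locally uniform convergence.

The same averaging and (b) give $\Theta_\Phi(t_\theta l)\ll\int\sup_u|\Phi(ux)|\,|\omega|$ for any $\Phi\in C_c(\mathcal T(\mathbb A))$ and any $\theta$. This proves boundedness. Since $\mathcal T\setminus Y$ is $L$-stable and null, it also lets us approximate any $\Phi$ by linear combinations of admissible functions. ∎

## 3. Integration along the fibres

Let $n\in E^\times$, and let $\omega_n=\omega/dn$ be the form on $Y_n$. Since $\bar Y_n$ has constant units and trivial Picard group, $\operatorname{Br}Y_n/\operatorname{Br}\mathbb Q$ embeds in the finite group $\operatorname{Br}\bar Y_n\cong\operatorname{Pic}\bar M$, and $Y_n$ satisfies the Hasse principle [Bo1]. The mass formula of Borovoi and Rudnick [BR], written with Brauer classes as in [CTX], reads
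$$\int_{[G]}\sum_{\xi\in Y_n(\mathbb Q)}f(g\xi)\,dg=\int_{Y_n(\mathbb A)}\delta_nf\,|\omega_n|,\qquad \delta_n(x)=\sum_{\beta\in\operatorname{Br}Y_n/\operatorname{Br}\mathbb Q}\ \prod_ve^{2\pi i\operatorname{inv}_v\beta(x_v)} .\tag{3.1}$$
In particular $0\le\delta_n\ll1$.

### 3.1. The main term

Let $\sigma=\prod\sigma_v$ be the density of $n_*(\Phi|\omega|)$ on $\mathbb A_E$, and put $z=\chi_E(t_\theta l)$. The terms $\beta=0$ contribute
$$|z|\sum_{n\in E^\times}\sigma(zn)\tag{3.2}$$
to the integral in Proposition 2.2(a).

Let $p\notin S$. By Lang's theorem, $\sigma_p(x)$ depends only on the ideal generated by $x$. It is $1+O(p^{-2})$ on units, because $G$ and $M$ have no characters. It is $1+O(p^{-1/2})$ on primes of degree one, by the Lang–Weil estimate for $D_a$. The other ideals carry mass $O(p^{-2})$. So $\sigma_p-1$ has $L^1$-norm $O(p^{-3/2})$ on $\mathcal O_E\otimes\mathbb Z_p$. Möbius inversion gives
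$$\prod_{p\notin S}\sigma_p(x)=\sum_{\mathfrak d\mid x}h(\mathfrak d),\qquad\sum_{\mathfrak d}\frac{|h(\mathfrak d)|}{N\mathfrak d}<\infty .\tag{3.3}$$

For fixed $\mathfrak d$, the corresponding part of (3.2) is a Riemann sum, and it converges because every $\theta_a\to\infty$. It is also $O(|h(\mathfrak d)|/N\mathfrak d)$, since the number of elements of $E^\times$ in an adelic box is bounded by a constant times its volume. By dominated convergence, (3.2) tends to $\int\sigma=\int\Phi\,|\omega|$. Truncating (3.3) also shows the following.

$$\text{A set of }o(|z|^{-1})\text{ values of }n\text{ contributes }o(1)\text{ to (3.2).}\tag{3.4}$$

*Proof of Proposition 2.2(b).* By (3.1) the integral is $\ll\int|x|\,\sigma(x)\,d^\times x$. Here $x$ runs over the ideles whose norm, in each factor of $E$, is prescribed up to a bounded factor. Fix the components of $x$ in $S\cup\{p\}$. By (3.3) the integral over the other components is $O(1)$. What remains is $\ll\prod_{v\in S\cup\{p\}}\int\sigma_v$. ∎

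### 3.2. The other terms

*Proof of Proposition 2.2(a).* Let $\beta\neq0$. The restriction $\operatorname{Pic}\bar H\to\operatorname{Pic}\bar M$ is bijective. So $\beta$ agrees geometrically with the restriction of one of the finitely many classes $\beta'\in\operatorname{Br}Y_K$ attached to the torsor $L\to Y$ and to $\operatorname{Pic}\bar H$ [San]. At a split prime $p$, the invariants of $\beta$ and $\beta'$ on $Y_n(\mathbb Q_p)$ differ by a constant. Moreover $\operatorname{inv}_p\beta'$ is constant on $L(\mathbb Q_p)$-orbits [CTX].

Since $\operatorname{Br}\bar{\mathcal T}=0$, purity shows that the residue of $\beta'$ along some $D_a$ is a geometrically non-trivial cyclic cover. Consider the points $x\in\mathcal T(\mathbb Z_p)$ with $|n_a(x)|=1/p$ and all other $n_b(x)$ units. For all but a proportion $O(1/p)$ of them, $\operatorname{inv}_p\beta'(x)$ is, up to sign, the Frobenius of this cover at $x\bmod p$. By Lang–Weil, the mean of $e^{2\pi i\operatorname{inv}_p\beta'}$ over these points is $O(p^{-1/2})$. The group $L(\mathbb Z_p)$ permutes the fibres of $n$ in this set transitively, so the same bound holds on each fibre.

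Fix $Q$. By the sieve of Eratosthenes, all but $o(|z|^{-1})$ of the relevant $n$ have such a split prime $p>Q$ for every $a$. By (3.4), the terms $\beta\ne0$ contribute $O(Q^{-1/2})+o(1)$. Let $Q\to\infty$. ∎

## 4. Non-divergence

For a representation of $L$, let $\|\cdot\|$ be the product of fixed local norms. Let $\mathfrak g$ be the Lie algebra of $G$, and put
$$\rho(l)=\max\Big(1,\ \max_{0\ne v\in\mathfrak g(\mathbb Q)}-\log\|lv\|\Big).$$
Define $\rho_i$ in the same way with $\mathfrak g_i$. We recall two facts of reduction theory. First, on each $G_i(\mathbb A)$-orbit in $[L]$, the set $\{\rho_i\ge r\}$ has measure $\ll e^{-cr}$. Second, every $l\in L(\mathbb A)$ can be written as
$$l=t\,b\,\gamma,\qquad t\in A,\quad\gamma\in L(\mathbb Q),\quad\log\|b_\infty^{\pm1}\|\ll\rho(l),\tag{4.1}$$
where $\deg b=0$ and the finite part of $b$ is bounded and is integral outside $S$.

**Proposition 4.1.** *With high probability, $\rho(l)\le|\theta|^{0.9}$.*

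**Lemma 4.2.** *Let $V=\bigwedge^\bullet\mathfrak g$. With high probability, $\|lv\|\ge\exp(-|\theta|^{0.85})$ for every non-zero $v\in V(\mathbb Q)$ fixed by $M_\xi$.*

We also note that $\mu$ and $|\omega|_p$ transform under $L(\mathbb Q_p)$ by the same character. So over the orbit of $\xi_0$ there is a disintegration with respect to $\pi(y)_p$:
$$\mu=\int\mu_x\,|\omega|_p(dx),\qquad g_*\mu_x=\mu_{gx}\quad(g\in L(\mathbb Q_p)).\tag{4.2}$$

*Proof of Proposition 4.1.* Fix a large split prime $p$. By Proposition 2.2(b), $\pi(y)_p\in Y(\mathbb Z_p)=L(\mathbb Z_p)\xi_0$ outside a set of mass $O(1/p)$. We may therefore condition on $\pi(y)_p=\xi_0$. By (4.2) the conditional measure is $M(\mathbb Q_p)$-invariant.

Let $u:\mathbb Q_p^k\to M(\mathbb Q_p)$ be a product of one-parameter unipotent groups with Zariski dense image. Suppose $y$ satisfies Lemma 4.2. Only finitely many lines have $\|lv\|<\exp(-|\theta|^{0.85})$, and $\|u(s)lv\|$ is unbounded for each of them. So on every large enough ball, $\sup_s\|u(s)lv\|\ge\exp(-|\theta|^{0.85})$ for all $v\neq 0$.

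Under this hypothesis, the theorem of Kleinbock and Tomanov [KT] states that $\rho(u(s)l)\ge|\theta|^{0.85}+r$ for a proportion $O(e^{-cr})$ of the ball. Integrate over $y$, let the ball grow, and use invariance. Finally let $p\to\infty$. ∎

We prove Lemma 4.2 in three steps.

### 4.1. A family of lattices

Modulo $L(\mathbb Q)$, write $l=t_\theta l_0g$ with $g\in G(\mathbb A)$, and with $l_0$ bounded and integral outside $S$. Put $n=n(\xi)$ and $x=g\xi$. Then $n$ lies in a fixed fractional ideal, and $|n_a|\ll e^{\theta_a}$. By (3.1), for given $l_0$ and $n$, the distribution of $x$ is bounded by a constant times the product measure $\Phi(t_\theta l_0x)|\omega_n|$.

Let $R$ be the space of $G$-equivariant maps $f:Y_n\to V$ over $\mathbb Q$. Evaluation at $\xi$ identifies $R$ with $V^{M_\xi}$, and $lf(\xi)=l_0f(x)$. So we must bound from below the first minimum of the lattice $\Lambda\subset R$ defined by the local norms $\|f(x_v)\|_v$.

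Let $\mathcal W_a\subset\mathcal T$ be given by $n_b=1$ for all $b\ne a$, and put $\tau=n_a$. The group $L_a=\bigcap_{b\ne a}\ker\chi_b$ is connected, and an open part of $D_a$ is induced from the $L_a$-variety $\{\tau=0\}$. So $\{\tau=0\}$ is geometrically irreducible and generically smooth. The $G$-equivariant maps $\mathcal W_a\setminus\{\tau=0\}\to V$ form a free module over the Laurent polynomials in $\tau$. A basis gives a matrix $\Psi_a$. All this is defined over the field of definition of $D_a$. Shrink $\mathcal W_a$ so that Theorem 1.3 applies to every exterior power of $\Psi_a$.

Suppose that $n$ generates a prime of degree one at $p\notin S$, corresponding to $a$. By Lang's theorem, some $k_p\in L(\mathbb Z_p)$ carries the fibre over $n$ to the fibre $\tau=p$ of $\mathcal W_a$. We may assume, for every $p\notin S$, that
$$x_p\in Y(\mathbb Z_p)\quad\text{or}\quad k_px_p\in\mathcal W_{a,p}.$$
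Indeed, by Proposition 2.2(b) this fails at $p$ on a set of mass $O(p^{-2})$. So we lose an arbitrarily small mass by enlarging $S$ and cutting $\Phi$ down at the new places. By (3.4) we may also assume that $n$ has at most $|\theta|^{0.1}$ prime factors.

### 4.2. Passing to the largest norms

Suppose that $\lambda_1(\Lambda)\ll\exp(-|\theta|^{0.85})$. Put $\epsilon=|\theta|^{-C}$ with $C$ large. Let $j$ be the first index with $\lambda_{j+1}\ge\epsilon^{-4}\lambda_j$, where minima beyond the rank are infinite. Let $f$ be a shortest vector of $\bigwedge^j\Lambda$. It has length at most $\exp(-\frac12|\theta|^{0.85})$, and the second minimum of $\bigwedge^j\Lambda$ is larger by a factor of at least $\epsilon^{-3}$.

Apply Corollary A.2 (stated and proved in Appendix A) at each $p\mid n$ outside $S$, with the other components of $x$ fixed. With high probability, at all these primes,
$$\|f\|_p^*:=\max_{w\in\mathcal W_{a,p}}\|f(k_p^{-1}w)\|_p\le\epsilon^{-1}\|f(x_p)\|_p .$$
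Put $\|f\|^*_v=\|f(x_v)\|_v$ at the other places. Then $f$ is a non-zero equivariant map from $Y_n$ to $V'=\bigwedge^jV$, and
$$\prod_v\|f\|_v^*\le\exp\big(-\tfrac13|\theta|^{0.85}\big).\tag{4.3}$$

### 4.3. A lower bound

The torus $H/M$ acts on $V'^M$. For each of its weights, choose a character $\chi$ of $L_K$ whose inverse extends that weight. Let $R_\chi$ be the space of maps $e:Y_K\to V'_K$ with $e(l\xi)=\chi(l)\,l\,e(\xi)$. After multiplying $\chi$ by a power of $\prod\chi_a$, these maps are regular on $\mathcal T$. Evaluation at any point $\xi$ identifies $\bigoplus R_\chi$ with $V_K'^{M_\xi}$. So $f=\sum f_\chi$ on $Y_n$, with $f_\chi\in R_\chi$.

Extend the local norms to $K$. At an infinite place, $\|f\|^*\asymp\max_\chi e^{\langle\chi,\theta\rangle}\|f_\chi\|$. At a finite place above $S$, $\|f\|^*\asymp\max_\chi\|f_\chi\|$. At the other places prime to $n$, the last relation is an equality.

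For each $a$, filter $R_\chi$ by the order of vanishing along $D_a$. Choose an adapted basis $e_{a,i}$, with orders $m_{a,i}$. We claim that the maps $n_a^{-m_{a,i}}e_{a,i}$, for all $\chi$ and $i$ together, are linearly independent on $\mathcal W_a\cap\{\tau=0\}$. Maps with different pairs $(\chi,m_{a,i})$ have different weights under $L_a$. A relation among maps with the same pair would spread to $D_a$ under $L$, which is impossible for an adapted basis. This proves the claim.

For $p\notin S$ these maps remain independent on the $\mathbb F_p$-points, by Lang–Weil. Hence, at a prime $\mathfrak P\mid n_a$ of $K$ not above $S$,
$$\|f\|^*_{\mathfrak P}\ge\max_i|c_i\,n_a^{m_{a,i}}|_{\mathfrak P},\qquad\text{where } f_\chi=\sum_i c_ie_{a,i}.\tag{4.4}$$

For a subspace $R'\subset R_\chi\otimes\bar K$, let $\deg_aR'$ be the sum of the orders in a basis adapted to $D_a$. The exterior product of a basis of $R'$ is a non-zero map, and it is divisible by $\prod n_a^{\deg_aR'}$. The quotient is regular on $\mathcal T$, so its weight is non-negative on $\mathcal C$. Thus
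$$\sum_a\theta_a\deg_aR'\le\langle\chi,\theta\rangle\dim R'.$$

This is the hypothesis of Lemma B.1 (stated and proved in Appendix B), which we apply to a fixed integral multiple of $n$. By (3.4), we may assume that its conclusion holds for every $\chi$. Choose $\chi$ with $f_\chi\ne0$, and a linear form $\phi$ from the lemma with $\phi(f_\chi)\neq0$. By (4.4), $|\phi(f_\chi)|\le\|f\|^*$ at all places outside $S$. At the places above $S$, the same holds up to a factor $\exp O(|\theta|^{0.8})$. The product formula now gives $\prod_v\|f\|_v^*\ge\exp(-O(|\theta|^{0.8}))$. This contradicts (4.3), and Lemma 4.2 is proved. ∎

## 5. Equidistribution

### 5.1. Inserting a prime

We define finitely many *types*. Each is a triple $(\mathcal W,\tau,s)$ over $K$, where $\mathcal W$ and $\tau$ are as in Theorem 1.3 and $s:\{\tau\ne0\}\to L$ is a morphism.

1. For each $a$, take an étale neighbourhood $\mathcal W\to\mathcal T$ of the generic point of $D_a$, with $\tau=n_a$ and $s(w)\xi_0=w$. It exists by Steinberg's theorem: the $H$-torsor $L\to Y$ splits over the fraction field of the strict henselization, which has cohomological dimension one.
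2. Take $\mathcal W=\mathbb A^1$ and $s(\tau)=h(\tau^{\pm1})$, where $h$ runs over finitely many additive or multiplicative one-parameter groups that generate $H$.

Let $p$ be split and let $\pi(y)_p\in Y(\mathbb Z_p)$. A *move* of a given type at $p$ multiplies $y$ on the left by $k's(w)k\in L(\mathbb Q_p)$. The three factors are chosen independently and uniformly, subject to
$$k,k'\in L(\mathbb Z_p),\qquad k\pi(y)_p=\xi_0,\qquad w\in\mathcal W(\mathbb Z_p),\qquad|\tau(w)|_p=1/p .$$
The move adds $\vartheta\log p$ to the degree, where $\vartheta\in\mathfrak a$ depends only on the type. Let $\mathcal A_p$ denote its action on measures, discarding the points where it is undefined.

**Lemma 5.1.** *Let $0<b<b'<1$. Choose a split prime with $|\theta|^b\le\log p\le|\theta|^{b'}$, with probability proportional to $1/p$. Then $\mathbb E_p\,\mathcal A_p\mu_{\theta-\vartheta\log p}-\mu_\theta\to0$ in total variation.*

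*Proof.* By (4.2), $\mathcal A_p\mu_{\theta-\vartheta\log p}=\varphi_p\mu_\theta$, where $\varphi_p$ is a function of $\pi(y)_p$ and $0\le\varphi_p\ll p$. By Proposition 2.2, $\mu_\theta(\varphi_p)=1+o(1)$. Making two moves shows that $\mu_\theta(\varphi_p\varphi_{p'})=1+o(1)$ for $p\ne p'$. The diagonal terms contribute $O\big((\sum1/p)^{-1}\big)=o(1)$ to $\mu_\theta\big((\mathbb E_p\varphi_p)^2\big)$. Hence $\mathbb E_p\varphi_p\to1$ in $L^2(\mu_\theta)$. ∎

**Lemma 5.2.** *Let $V$ be a fixed representation of $L$, trivial on the centre. Let $\xi\in Y(\mathbb Q)$, and let $v\in V(\mathbb Q)$ be a vector not fixed by $L$. Suppose both have height $\exp O(|\theta|)$. Then there is a type with the following property. For all but $O(|\theta|)$ split primes $p$, and all but a proportion $O(1/p)$ of the pairs $(w,k)$ with $k\xi=\xi_0$, we have $\|s(w)kv\|_p\ge p\|v\|_p$.*

*Proof.* Choose $k_0\in L(\bar{\mathbb Q})$ with $k_0\xi=\xi_0$, and put $v_0=k_0v$. If $H$ does not fix $v_0$, then $s(\tau)v_0$ has a pole for a type of the second kind. If $H$ fixes $v_0$, then $l\xi_0\mapsto lv_0$ is a non-constant $T$-invariant map on $Y$. It cannot extend to $\mathcal T$, because $X$ is projective. So it has a pole along some $D_a$.

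In both cases $s(w)kv$ has a pole along $\tau=0$ on the product of $\mathcal W$ with the irreducible variety $\{k:k\xi=\xi_0\}$. The non-vanishing of a polar coefficient is a constructible condition on $(\xi,v)$ over $\mathbb Z$. It therefore persists modulo $p$ unless $p$ divides a non-zero integer of size $\exp O(|\theta|)$. Now apply Lang–Weil. ∎

### 5.2. A spectral gap

Fix $m$ so large that, for split $q$, conjugation by any move at $q$ carries the kernel of $L(\mathbb Z_q)\to L(\mathbb Z/q^m)$ into $L(\mathbb Z_q)$. Let $\iota=\bigoplus_{j\le j_0}\mathrm{Ad}^{\otimes j}$. Let $\mathcal V$ be the algebra spanned by $\iota(L)$, and put $N_0=\dim\mathcal V$. By Nori's theorem [No] and Jordan's theorem, we can fix $j_0$ so that, for large split $q$, every proper subgroup of $G(\mathbb F_q)$ maps into a hyperplane of $\mathcal V\otimes\mathbb F_q$.

**Lemma 5.3.** *There is $\delta>0$ with the following property for large split $q$. Let $\nu$ be a measure of mass at most $1$ on $L(\mathbb Z/q^m)$, which gives mass at most $q^{-1/(2N_0)}$ to the preimage of each such hyperplane. Then $\|\varpi(\nu)\|\le q^{-\delta}$ for every irreducible representation $\varpi$ that is non-trivial on $G(\mathbb Z/q^m)$.*

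*Proof.* This is the argument of Bourgain and Gamburd [BG]. We may normalize $\nu$, at the cost of halving the exponent. Let $\bar L$ be the image of $L(\mathbb Z/q^m)$ in the adjoint group, and let $\nu_s$ be the image of $(\check\nu*\nu)^{*s}$. We claim that $\|\nu_s\|_2^2\le q^{1/2}/|\bar L|$ for some bounded $s$.

Suppose not. Then for any fixed $\epsilon>0$, some bounded $s$ has $\|\nu_{2s}\|_2\ge q^{-\epsilon}\|\nu_s\|_2$. The Balog–Szemerédi–Gowers lemma gives a $q^{O(\epsilon)}$-approximate subgroup $\mathcal B$ of size at most $q^{O(\epsilon)-1/2}|\bar L|$, a translate of which has mass at least $q^{-O(\epsilon)}$. Up to a bounded index and a bounded centre, we may regard $\mathcal B$ as lying in $G(\mathbb Z/q^m)$.

By the product theorem [BGGT, §8], a $J$-approximate subgroup of $G(\mathbb F_q)$ either has density at least $J^{-C}$ or is covered by $J^C$ cosets of a proper subgroup. Our hypothesis excludes the second case. By quasirandomness, $\mathcal B^3$ then maps onto $G(\mathbb F_q)$.

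The map $G(\mathbb Z/q^2)\to G(\mathbb F_q)$ splits over no simple factor. So $\mathcal B^9$ contains an element of its kernel with a non-zero component in any given factor. Boundedly many commutators with lifts of root elements, conjugations and products then give the whole kernel. Since $\mathfrak g$ is perfect, further commutators give the deeper layers. So a bounded power of $\mathcal B$ is all of $G(\mathbb Z/q^m)$. Hence $|\mathcal B|\ge q^{-O(\epsilon)}|\bar L|$, a contradiction.

The absolute value of a matrix coefficient of $\varpi$ is a function on $\bar L$, and $\dim\varpi\gg q$. By Cauchy–Schwarz and Schur orthogonality, $\|\varpi(\nu)\|^{2s}\le\|\nu_s\|_2(|\bar L|/\dim\varpi)^{1/2}\ll q^{-1/4}$. ∎

### 5.3. Many insertions

A *round* is a sequence of moves, one of each type. A *stage* consists of $N_0+1$ rounds, and a *block* of $N_0-1$ stages. We use $N$ blocks, where $N\delta\ge m\dim L+1$. Fix $\kappa>0$ so that the total number of moves is at most $1/(200\kappa)$.

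Let $0<u\le0.9$, and make the following hypothesis.

$$\text{As }\theta\to\infty,\ \rho\le|\theta|^u\text{ with high probability.}\tag{$P_u$}$$

The $j$-th move is made at a prime $p_j$. After all of them comes a last move at a prime $q$. The primes are chosen as in Lemma 5.1, in the ranges
$$|\theta|^{1-10j\kappa}\le\log p_j\le|\theta|^{1-(10j-1)\kappa},\qquad|\theta|^{u+\kappa}\le\log q\le|\theta|^{u+2\kappa}.$$
The type of the last move is the one that Lemma 5.2 gives for $\xi_0$ and a non-zero vector of $\mathfrak g_i$. So with high probability this move does not preserve $\mathfrak g_i(\mathbb Z_q)$.

Cut each range into intervals $[P,P+P/\log|\theta|]$. Each contains $P^{1-o(1)}$ split primes, and replacing a prime by $P$ in the degree changes the measure by $o(1)$. By Lemma 5.1, up to $o(1)$ we can therefore sample $\mu_\theta$ as follows. First choose the intervals. Then choose a base point $(l,\xi)$ from $\mu_{\theta'}$, for the appropriate $\theta'=\theta+o(|\theta|)$. Then make the moves, independently of each other.

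A *configuration* is a set of moves at some of the $p_j$. It is *tame* if $\rho\le2|\theta|^u$ after every subset of its moves. By Lemma 5.1 and $(P_u)$, the full configuration is tame with high probability.

We now fix the intervals and a base point for which this remains true, represented with $\gamma=1$ in (4.1). Then $\xi$ has height $\exp O(|\theta|)$. For a configuration $\mathbf c$, let $\gamma(\mathbf c)$ be the rational factor in (4.1) of the modified $l$. If two tame configurations differ only at primes up to $P$, then $\gamma(\mathbf c')\gamma(\mathbf c)^{-1}$ has height $P^{O(1)}$.

Let $\gamma_j$ be the factor after the first $j$ blocks, and let $Q_j$ be the size of the smallest prime in block $j$. The next proof uses escape from subvarieties, as in [EMO].

**Lemma 5.4.** *Fix the blocks before the $j$-th, and a proper subspace $W\subset\mathcal V$. The probability that the first $j$ blocks are tame and $\iota(\gamma_j)\in W$ is at most $Q_j^{-1/10}$.*

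*Proof.* Let $P_d$ be the size of the smallest prime in stage $d$ of the block. We show by induction that if $\dim W\le d$, the probability is at most $P_d^{-1/10}$, even when the stages after the $d$-th are fixed. If $W$ is $L$-stable, and in particular if $d=0$, it contains no $\iota(\gamma)$. So suppose that $W$ is not $L$-stable.

Let $\Sigma_r\subset L(\mathbb Q)$ be the set of elements of height at most the $C$-th power of the size of the largest prime in round $r$ of stage $d$. For $C$ large, it contains all the quotients $\gamma'\gamma^{-1}$ of tame configurations that differ only in that round. Let $\mathfrak A_r$ be the algebra generated by those $\iota(\sigma)$, $\sigma\in\Sigma_r$, that preserve $W$. These are decreasing proper subalgebras of $\mathcal V$. So $\mathfrak A_r=\mathfrak A_{r+1}=:\mathfrak A$ for some $r$.

Let $P$ be the size of the smallest prime in round $r$. Since $\mathfrak A=\mathfrak A_{r+1}$, the line $\ell=\bigwedge^{\dim\mathfrak A}\mathfrak A$ has height $P^{o(1)}$. It is not $L$-stable under left multiplication, because $1\in\mathfrak A\ne\mathcal V$.

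Resample round $r$, obtaining $\gamma$ and $\gamma'=\sigma\gamma$. The square of our probability is at most the probability that both configurations are tame and both elements lie in $W$. If $\sigma W\ne W$, then $\gamma$ lies in the smaller space $W\cap\sigma^{-1}W$. By induction and a union bound over $\sigma$, this has probability at most $P_{d-1}^{-1/10+o(1)}\le P_d^{-1}$; for $d=1$ it is impossible.

If $\sigma W=W$, then $\sigma\ell=\ell$. So $\gamma'v\in\ell$, where $v$ spans $\gamma^{-1}\ell$. Fix $\gamma$, and consider the move in the resampled round whose type Lemma 5.2 assigns to $(\xi,v)$. With that move, the image of $v$ has norm at most $P^{o(1)}$, by tameness and (4.1). Without it, the image has norm at least $P^{-o(1)}$, again by tameness. So the move multiplies the norm by at most $P^{o(1)}$. By Lemma 5.2 this has probability at most $P^{-1/2}$. ∎

Put $h_j=\gamma_j\gamma_{j-1}^{-1}$. When the first $j$ blocks are not tame, redefine $h_j=1$, and put $\gamma_j=h_j\cdots h_1$. Let
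$$\Delta=1\ \text{ if }u\le5\kappa,\qquad\Delta=\exp(|\theta|^{u-5\kappa})\ \text{ otherwise}.$$
For a measure $\nu$ on $L(\mathbb Z/q^m)$, let $\nu^G$ be its average under $G(\mathbb Z/q^m)$. The conditioning device in the next proof is the one used in [RT].

**Lemma 5.5.** *Let $\zeta$ be a random variable with at most $Q_j^{o(1)}$ values, such that $q$ is independent of $\zeta$ and the blocks jointly. Consider the law of $\gamma_j\bmod q^m$ given $\zeta$ and $q$. After removing a part of expected mass $o(1)$, it is at most $\Delta^j\nu$, where $\nu$ has mass at most $1$ and $\|\nu-\nu^G\|_2\le q^{-j\delta}$.*

*Proof.* The case $j=0$ is trivial. Let $\mathbf c$ denote the first $j-1$ blocks.

Consider the law of $h_j$ given $(\zeta,\mathbf c)$. Discard the non-tame part, and the values of $\zeta$ whose probability given $\mathbf c$ is below $Q_j^{-1/20}$. By Lemma 5.4, what remains gives mass at most $Q_j^{-1/20}$ to each rational hyperplane. So $N_0$ independent samples are linearly independent in $\mathcal V$, apart from a mass $O(Q_j^{-1/20})$. Their determinant has $O(|\theta|)=q^{o(1)}$ prime factors.

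It follows that the $N_0$-th power of the largest mass of a hyperplane modulo $q$ has mean at most $q^{-1+o(1)}$ over $q$. Thus Lemma 5.3 applies for all but a proportion $o(1)$ of the primes $q$.

Now let $J=\lceil|\theta|^{8\kappa}\rceil$. Draw $h^{(1)},\dots,h^{(J)}$ independently from the law of $h_j$ given $(\zeta,\mathbf c)$. Choose $s$ uniformly in $\{0,\dots,J-1\}$, and put $\zeta'=(\zeta,s,h^{(1)},\dots,h^{(s)})$. By the chain rule for mutual information, for each $q$,
$$I\big(\gamma_{j-1}\bmod q^m;\,h_j\mid\zeta'\big)\le\frac{\log|L(\mathbb Z/q^m)|}J\ll|\theta|^{u-6\kappa}.$$
So, given $\zeta'$ and apart from an expected mass $o(1)$, the joint law of these two variables is at most $\Delta$ times the product of its marginals. This is Pinsker's inequality when $\Delta=1$. Otherwise it is Markov's inequality for the logarithm of the density.

The variable $\zeta'$ has $Q_{j-1}^{o(1)}$ values, so the induction hypothesis applies to $\gamma_{j-1}$ given $\zeta'$. The law of $h_j$ given $\zeta'$ is a mixture of its laws given $(\zeta,\mathbf c)$. After removing an expected mass $o(1)$, it therefore satisfies the conclusion of Lemma 5.3.

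Remove both exceptional parts from the joint law first, and then bound it by $\Delta$ times the product. The law of $h_j\gamma_{j-1}$ is then at most $\Delta^j$ times a convolution with the required norm. Average over $\zeta'$. ∎

### 5.4. The last insertion

**Lemma 5.6.** *Let $\phi,\phi^+$ be bounded $\mathcal K$-invariant functions on $A\backslash[L]$. Suppose that $\phi(x)\le\phi^+(u_0x)$ for all $u_0$ in a fixed neighbourhood $\mathcal U$ of $1$ in $L(\mathbb Q_S)$. Let $b\in L(\mathbb Q_S)$, and suppose that $g\in L(\mathbb Q_q)$ does not preserve $\mathfrak g_i(\mathbb Z_q)$. Then*
$$\int_{G_i(\mathbb Z_q)}\phi(bgk)\,dk\le(\phi^+)^{G_i}(bg)+O\big(e^{C\rho(b)}q^{-c}\|\phi^+\|_\infty\big).$$

*Proof.* The function $h\mapsto\phi^+(bgh)$ on $[G_i]$ is invariant under the hyperspecial group $\mathcal K_q=g^{-1}G_i(\mathbb Z_q)g$. We use the known bounds towards the Ramanujan conjecture [Cl, GMO]: a $\mathcal K_q$-fixed unit vector of $L^2_0([G_i])$ has matrix coefficient $O(q^{-c})$ on $G_i(\mathbb Q_q)\setminus\mathcal K_q$.

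The group $\mathcal K_q\cap G_i(\mathbb Z_q)$ is proper in $G_i(\mathbb Z_q)$, so its index is $\gg q$. Hence the $G_i(\mathbb Z_q)$-average of our function is within $O(q^{-c}\|\phi^+\|_\infty)$ of its mean in $L^2$, after decreasing $c$. This average is at least the left side of the lemma at every $h\in G_i(\mathbb A)\cap(b^{-1}\mathcal Ub\times\mathcal K)$. The image of that set in $[G_i]$ has measure $\gg e^{-C\rho(b)}$. ∎

*Proof of Theorem 2.3.* Assume $(P_u)$, and write the point reached after the $N$ blocks in the form (4.1). Let $g\in L(\mathbb Q_q)$ be the component at $q$ after the last move. Modulo $A$, $\mathcal K$ and $L(\mathbb Q)$, the final point is
$$b_S\cdot(g\gamma_N^{-1})_q .$$
It depends on the second factor only through $g$ and $\gamma_N\bmod q^m$. Given $q$, the element $g$ is independent of the blocks.

Let $\zeta$ be a point of a fixed fine net close to $b_S$. It takes $\exp O(|\theta|^u)=Q_N^{o(1)}$ values, so Lemma 5.5 applies with $j=N$. By the choice of $N$, we have $\|\nu-\nu^G\|_1\le1/q$. We may then integrate against $\nu^G$ by Lemma 5.6. The errors are negligible, since $\Delta^Ne^{C\rho(\zeta)}=q^{o(1)}$.

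Suppose first that $u>5\kappa$. Take for $\phi$ and $\phi^+$ the indicators of $\{\rho_i\ge r\}$ and $\{\rho_i\ge r-1\}$, where $r\sim\frac12|\theta|^{u-4\kappa}$. We get
$$\mu_\theta(\rho_i\ge r+1)\ll\Delta^Ne^{-cr}+o(1)=o(1).$$
This holds for every $i$, so $(P_u)$ implies $(P_{u-4\kappa})$.

Starting from Proposition 4.1, we reach some $u\le5\kappa$ in finitely many steps. Then $\Delta=1$, so the law of $\gamma_N\bmod q^m$ given $\zeta$ and $q$ is on average within $o(1)$ of $\nu^G$. Apply Lemma 5.6 to $\pm(\phi-\phi^{G_i})$, with these functions plus a small constant $\epsilon$ in the role of $\phi^+$. This gives $\limsup|\int(\phi-\phi^{G_i})\,d\mu_\theta|\ll\epsilon$. ∎

## 6. Computation of the constant

We regard $\operatorname{Pic}(X)^\vee_{\mathbb R}$ as the subspace of $\mathfrak a$ corresponding to $T$.

**Lemma 6.1.** *The interior of $\mathrm{Eff}^\vee$ lies in the interior of $\mathcal C$.*

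*Proof.* For $\theta$ in the first interior, $\langle D,\theta\rangle\gg|D|$ for all effective $D\in\operatorname{Pic}\bar X$. So it suffices to show that the weights of $A$ on the sections of $D$ are $O(|D|)$. Choose an ample $D_0$ such that $D_0\pm D'$ is effective for each $D'$ in a basis of $\operatorname{Pic}\bar X$. Multiply an eigensection of $D$ by $O(|D|)$ fixed eigensections of these classes. We obtain an element of degree $O(|D|)$ in the finitely generated section ring of $D_0$, and such an element has weight $O(|D|)$. ∎

*Proof of Theorem 1.1.* We use the descent formalism of [CTS, Sa]. Finitely many universal torsors have adelic points, and each rational point lifts to exactly one of them. Fix one, with projection $\mathrm{pr}:\mathcal T\to X$.

The metric gives a continuous positive function $\|\cdot\|$ on $\mathcal T(\mathbb A)$. It satisfies $\|t\xi\|=|\chi_\omega(t)|\,\|\xi\|$ for $t\in T(\mathbb A)$, and it equals $\mathrm{Ht}\circ\mathrm{pr}$ on rational points. Give $T(\mathbb A)$ its Tamagawa measure, and choose $\Phi\in C_c(\mathcal T(\mathbb A))$ with $\int_{T(\mathbb A)}\Phi(t\xi)\,dt=\varphi(\mathrm{pr}\,\xi)$. The contribution of $\mathcal T$ to the sum in Theorem 1.1 is
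$$\int_{[T]}\ \sum_{\xi\in Y(\mathbb Q)}\Phi(t\xi)\,1\big[\|t\xi\|\,e^{\langle-K_X,\deg t\rangle}\le B\big]\,dt .$$

The sections of an effective class $D$ have no common zero on $Y$. By the product formula, only those $t$ with $\langle D,\deg t\rangle\ge-C_D$ contribute. Finitely many $D$ define a cone as close to $\mathrm{Eff}^\vee$ as we wish, and $-K_X$ is big [FZ]. By the boundedness in Theorem 2.1, directions outside $\mathrm{Eff}^\vee$ or near its boundary therefore contribute an arbitrarily small multiple of $B(\log B)^{r_X-1}$.

In the other directions, Lemma 6.1 lets us apply Theorem 2.1, after a partition of unity on whose pieces $\|\cdot\|$ is nearly constant. With $\tau(T)$ the Tamagawa number of $T$, the contribution is
$$\big(1+o(1)\big)\,\tau(T)\,\alpha(X)\,B(\log B)^{r_X-1}\int\Phi(\xi)\,\|\xi\|^{-1}|\omega| ,$$
where we may assume $\varphi>0$.

Locally, $\|\xi\|^{-1}|\omega|$ is the product of the Haar measure of $T$ and the local factor of $\tau_X$. The convergence factors for $T$ and $X$ are reciprocal. So the last integral equals the integral of $\varphi\,d\tau_X$ over $\mathrm{pr}\,\mathcal T(\mathbb A)$.

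Let $s_T$ be the order of the kernel of $H^1(\mathbb Q,T)\to\prod_vH^1(\mathbb Q_v,T)$. Since $\operatorname{Br}\bar X=0$, the sets $\mathrm{pr}\,\mathcal T(\mathbb A)$ cover $X(\mathbb A)^{\mathrm{Br}}$ exactly $s_T$ times. Ono's formula $s_T\,\tau(T)=\beta(X)$ completes the proof. ∎

## Appendix A. Non-divergence at a large prime

### A.1. Multiplicities on Witt vectors

Let $\mathbf W_k$ be the scheme of Witt vectors of length $k$ over $\mathbb F_p$, so that $\mathbf W_k(\mathbb F_p)=\mathbb Z/p^k$. Give the $j$-th coordinate, $j\ge0$, the weight $p^j$. The $j$-th coordinate of a sum is then homogeneous of weight $p^j$. That of a product is homogeneous of weight $p^j$ in each factor.

Let $\mathbf Q$ be a product of such groups, and let $f$ be a polynomial on $\mathbf Q$ over an algebraically closed field. Its *degree* is the highest weight occurring in $f$. Its *multiplicity* at $z$ is the lowest weight occurring in $f(z+\cdot)$. Translations preserve degrees.

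**Lemma A.1.** *(a) If $f\ne0$ has degree at most $d$, then its average multiplicity on $\mathbf Q(\mathbb F_p)$ is at most $d/p$.*

*(b) Suppose that $s$ distinct translates of an irreducible variety $Z$ of codimension $c$ are components of the zero set of a family of polynomials of degree at most $d$. Suppose that each of the polynomials has multiplicity at least $\nu$ at every point of these translates. Then $s\le(d/\nu)^c$.*

*Proof.* (a) The product of the translates of $f$ by $\mathbf Q(\mathbb F_p)$ has the form $g\circ(\mathrm{Fr}-1)$. The highest part of the Lang map $\mathrm{Fr}-1$ is $\mathrm{Fr}$, and its lowest part is $-1$. So composition with it multiplies degrees by $p$ and preserves the multiplicity at $0$. The sum of the multiplicities of $f$ is thus $\operatorname{mult}_0g\le\deg g\le d\,|\mathbf Q(\mathbb F_p)|/p$.

(b) Take $c$ generic linear combinations of the family. The translates are components of their zero scheme, with some multiplicities $m_1,\dots,m_s$. Let $\phi$ be the finite flat map which substitutes a $p^j$-th power for each coordinate of weight $p^j$. It turns weights into ordinary degrees.

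Put $e=\deg\phi^*[Z]$. This number is determined by the growth of the weighted Hilbert function of $Z$, so it is the same for all translates. Bézout's inequality gives $\sum m_ie\le d^c$.

Now translate a general point of the $i$-th component to the origin. The pulled-back equations vanish there to order at least $\nu$. So the cycle they define has multiplicity at least $\nu^c$ at the origin, and hence $m_ie\ge\nu^c$. ∎

### A.2. Proof of Theorem 1.3

*Preparation.* Put $\Psi$ in Smith normal form over the local ring at the generic point of $\mathcal Z=\{\tau=0\}$, and shrink $\mathcal W$. Rescale the identification of $R\otimes\mathbb Q_p$. The dual lattice then has the form
$$\Lambda_w^*=\ker\big(\pi_w:\Lambda\to Q\big),\qquad Q=\bigoplus_i\mathbb Z/p^{a_i},\quad0\le a_i\le k .$$
Here $\Lambda$ is a fixed lattice. In a basis of $\Lambda\otimes\mathbb Z_p$, the surjection $\pi_w$ is given by an invertible matrix of regular functions on $\mathcal W$. The integers $a_i$ and $k\geq 1$ do not depend on $p$.

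Put $q=\sum a_i$ and $\mathbf Q=\prod\mathbf W_{a_i}$. We have $\Lambda^*\subset\Lambda_w\subset p^{-k}\Lambda^*$, and $\lambda_1(\Lambda^*)\ge1$ by hypothesis. So we may assume that $q>0$ and $\epsilon>p^{-k}$. After replacing $\epsilon$ by $\epsilon^{1/k}$, it suffices to treat small $\epsilon\ge1/p$.

Shrink $\mathcal W$ to a standard smooth affine variety with étale coordinates $x_1,\dots,x_m,\tau$, such that $\mathcal Z$ is finite étale over an open set $\{h\ne0\}\subset\mathbb A^m$. The points of $\mathcal W_p$ modulo $p^k$ are the $\mathbb F_p$-points of the Greenberg transform
$$\mathbf V\cong\mathcal Z_{\mathbb F_p}\times\mathbb A^{m(k-1)} .$$
This variety is geometrically irreducible, and $|\mathbf V(\mathbb F_p)|\asymp p^{mk}$. Define multiplicities on $\mathbf V$ through the étale map $x:\mathbf V\to\mathbf W_k^m$. Define degrees by giving weight $1$ to fixed generators of $\mathcal O(\mathcal Z)$, and the usual weights to the coordinates of $x$.

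We need three facts. Let $\phi$ be a fixed regular function on $\mathcal W$.

1. The $j$-th Witt coordinate of $\phi$ has degree $O(p^j)$ on $\mathbf V$. Indeed, Newton's iteration expresses $\phi$ as a polynomial of bounded degree in the $x_i$ and the Teichmüller lifts of the generators.
2. The $j$-th coordinate of $\phi-\phi(w)$ has multiplicity at least $p^j$ at $w$. Indeed, $\phi-\phi(w)$ lies locally in the ideal generated by the $x_i-x_i(w)$.
3. A non-zero function $g$ of degree $d$ has average multiplicity $O(d/p)$ on $\mathbf V(\mathbb F_p)$. Indeed, its norm to $\mathbf W_k^m$, multiplied by a power of $h$, is a non-zero polynomial of degree $O(d)$ divisible by $g$. Lemma A.1(a) applies to it.

*An auxiliary polynomial.* Call $w$ *bad* if $\lambda_1(\Lambda_w)<\epsilon$. Put $D=mk+q$, and suppose that the bad points have probability greater than $C\epsilon^{1/D}$, with $C$ large. Let $\mathcal B$ be the set of vectors of $\Lambda$ of length at most $1$, and write $j\mathcal B$ for its $j$-fold sumset.

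For bad $w$, a short vector of $\Lambda_w$ lies outside $\Lambda^*$, so it defines a non-trivial character $Q\to\mathbb R/\mathbb Z$. This character has order at least $p$, and it maps $\pi_w(q\mathcal B)$ into $[-q\epsilon,q\epsilon]$. Hence $|\pi_w(q\mathcal B)|\ll\epsilon p^q$.

So there are $O(\epsilon p^D)$ points $(x(w),\pi_w(b))$ in $\mathbf W_k^m\times\mathbf Q$ with $w$ bad and $b\in q\mathcal B$. Take $\mu$ very large. By counting monomials, there is a polynomial $f\ne0$ with multiplicity at least $\mu$ at all these points, and of degree
$$d\ll\epsilon^{1/D}p\,\mu .$$

For $b\in q\mathcal B$, expand $f(x(w),\pi_w(b)+z)=\sum_Ig_I(w)z^I$. By (1), $g_I$ has degree $O(d)$. By (2), if $z^I$ has weight at most $\mu/2$, then $g_I$ has multiplicity at least $\mu/2$ at every bad point. By (3), such a $g_I$ vanishes identically.

Let $\Omega$ be an algebraic closure of the function field of $\mathbf V$, and let $\pi:\Lambda\to\mathbf Q(\Omega)$ be the generic map. We have found a non-zero $f_0\in\Omega[\mathbf Q]$, of degree at most $d$, with multiplicity at least $\mu/2$ on $\pi(q\mathcal B)$.

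*The zero estimate.* Put $\nu=\mu/(2q+2)$. Then $d/\nu\ll\epsilon^{1/D}p$, so we may assume $d/\nu<p$. For $0\le j\le q$, let
$$Z_j=\{z:\operatorname{mult}_{z+\pi(b)}f_0\ge(j+1)\nu\ \text{ for all }b\in j\mathcal B\}.$$
These are decreasing proper closed subsets of $\mathbf Q$ containing $0$. So $\dim Z_j=\dim Z_{j+1}=q-c$ for some $j$, with $c\ge1$. Let $Z$ be a component of $Z_{j+1}$ of this dimension.

The set $Z_j$ is defined by Taylor coefficients of translates of $f_0$. These have degree at most $d$, and multiplicity at least $\nu$ along $Z+\pi(b)$ for each $b\in\mathcal B$. Put
$$\Lambda'=\{b\in\Lambda:Z+\pi(b)=Z\}.$$
By Lemma A.1(b), $\mathcal B$ meets at most $(d/\nu)^c$ cosets of $\Lambda'$.

Take $z\in Z$ and a basis $b_1,\dots,b_r$ of $\Lambda'$. Pull the equations of $Z_j$ back to $\mathbf W_k^r$ by the map $(u_i)\mapsto z+\sum u_i\pi(b_i)$. They have degree at most $d$, and multiplicity at least $\nu>d/p$ at every $\mathbb F_p$-point. By Lemma A.1(a) they vanish. So the image of this map has dimension at most $q-c$. That dimension cannot increase under specialization, and therefore
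$$|\pi_w(\Lambda')|\le p^{q-c}\qquad\text{for every }w\in\mathcal W_p .$$

*Conclusion.* Let $R_1$ be the span of the vectors of $\Lambda'$ of length at most $2$. Their number is $\ll1/\operatorname{covol}(R_1\cap\Lambda')$. It is also at least $(\nu/d)^c|\mathcal B|\gg(\nu/d)^c/\operatorname{covol}\Lambda$. So for every $w$,
$$\operatorname{covol}(R_1^\perp\cap\Lambda_w)=\frac{\operatorname{covol}(R_1\cap\Lambda_w^*)}{\operatorname{covol}\Lambda_w^*}\le\frac{p^{q-c}\operatorname{covol}(R_1\cap\Lambda')}{p^q\operatorname{covol}\Lambda}\ll\Big(\frac d{p\nu}\Big)^c\ll\epsilon^{1/D}.$$
For small $\epsilon$ this is less than $1$. Then $R_1^\perp\ne0$, and we have contradicted the hypothesis. ∎

**Corollary A.2.** *Drop the hypothesis on covolumes in Theorem 1.3. For small $\epsilon$, the following holds outside a set of $w$ of probability $O(\epsilon^c)$. If $\lambda_2(\Lambda_w)\ge\epsilon^{-3}\lambda_1(\Lambda_w)$ and $v$ is a shortest vector of $\Lambda_w$, then $\operatorname{covol}(\mathbb Qv\cap\Lambda_{w'})\le\epsilon^{-1}|v|$ for all $w'$.*

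*Proof.* Rescale so that the minimum over $R'\neq0$ of $\max_w\operatorname{covol}(R'\cap\Lambda_w)^{1/\dim R'}$ equals $1$, and let $R'$ attain it. Discard the $w$ with $\lambda_1<\epsilon$. For the remaining $w$ with the stated gap, $\lambda_2\ge\epsilon^{-2}$. By Minkowski's theorem, every non-zero subspace other than $\mathbb Qv$ then has covolume greater than $1$. So $R'=\mathbb Qv$, and its covolume is always at most $1\le\epsilon^{-1}|v|$. ∎

## Appendix B. A lemma on small solutions of congruences

Let $E$ be an étale algebra split by $K$, and write $n\mapsto n_a$ for the homomorphisms $E\to K$. Let $R$ be a $K$-space. For each $a$, fix a basis $e_{a,i}$ and integers $m_{a,i}\ge0$. They define a filtration whose $m$-th step is spanned by the $e_{a,i}$ with $m_{a,i}\ge m$. Let $\deg_aR'$ be the sum of the weights in a basis of $R'$ adapted to this filtration.

**Lemma B.1.** *Let $s\to\infty$. Let $\theta_a\asymp s$ be equal for conjugate $a$, and let $\Xi=O(s)$. Suppose that*
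$$\sum_a\theta_a\deg_aR'\le\Xi\dim R'\qquad\text{for all subspaces }R'\subset R\otimes\bar K .$$
*Then for all but $o(\prod e^{\theta_a})$ of the $n\in\mathcal O_E$ with all $|n_a|\ll e^{\theta_a}$, the space $R^*$ has a basis of integral forms $\phi$ such that*
$$\phi(e_{a,i})\in n_a^{m_{a,i}}\mathcal O_K\quad\text{for all }a,i,\qquad\|\phi\|\le e^{\Xi+O(s^{0.8})}\ \text{ at every infinite place}.$$

*Proof.* We expand $n$ in a variable base, and solve the congruences with polynomials. Put $B=\lceil\exp s^{0.6}\rceil$, $d_a=\lfloor\theta_a/\log B\rfloor-1$, and $d=s^{0.4}\asymp d_a$.

Consider polynomials $N\in\mathcal O_E[x]$ with $\deg N_a\le d_a$. In a fixed integral basis, let the lower coefficients have coordinates in $[0,2B]$, and let the top coefficient have coordinates $O(e^{\theta_a}B^{-d_a})$. There are at most $C^d\prod e^{\theta_a}$ such polynomials. For each integer $x_0\in[B,2B]$, each of our $n$ equals some $N(x_0)$.

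Let $\mathcal E_N\subset R^*\otimes\mathcal O_{\mathbb P^1}$ be the sheaf of those $\phi$ for which $N_a^{m_{a,i}}$ divides $\phi(e_{a,i})$ for all $a$ and $i$. We claim that for generic $N$, all its summands have degree at least $-D_0$, where $D_0=\Xi/\log B+O(1)$.

First take $N_a=(x-x_a)^{d_a}$, with the $x_a$ distinct. Then $d/dx$ is a connection on $\mathcal E_N$ with logarithmic poles at the $x_a$. As in the Grauert–Mülich theorem, if the degrees of the summands have a gap larger than the number of poles, the subbundle above the gap is horizontal. It is therefore the annihilator of a constant subspace $R'$. Take the lowest such gap, or $R'=R$ if there is none. The quotient bundle has degree $-\sum d_a\deg_aR'$, and the degrees of its summands differ by $O(1)$. So the hypothesis gives the claim for this $N$.

When the $N_a$ are pairwise coprime and of exact degree $d_a$, the claim says that $H^1(\mathcal E_N(D_0-1))=0$. This is a rank condition on a linear system of size $O(d)$. So it holds outside a hypersurface of degree $O(d)$, and hence for all but a proportion $O(d/B)$ of our polynomials.

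Fix a polynomial for which it holds, and put $k=\lceil\sqrt d\rceil$. The integral sections of $\mathcal E_N(D_0+k)$, together with their quotients by the $N_a^{m_{a,i}}$, are the integer solutions of a linear system of size $O(d)$ with coefficients $B^{O(1)}$. The lattice of solutions has covolume $B^{O(d)}$. So all its successive minima except the last $k$ are at most $B^{O(d/k)}$.

The sections of this size thus span a subspace of codimension at most $k$. They cannot all lie in a hyperplane of the generic fibre. Indeed, $\mathcal E_N(D_0)$ is globally generated, so it has a section $\phi$ outside that hyperplane. Then $\phi,x\phi,\dots,x^k\phi$ are independent modulo the hyperplane.

Choose $\dim R$ of these small sections with non-zero determinant. The determinant vanishes at $O(d)$ values of $x_0$. At any other $x_0$, their values form a basis which satisfies the congruences for $n=N(x_0)$. Its size is at most $B^{O(d/k)}(2B)^{D_0+k}=e^{\Xi+O(s^{0.8})}$.

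In all, $O(d\,C^d\prod e^{\theta_a})$ pairs $(N,x_0)$ are excluded. An exceptional $n$ accounts for at least $B$ of them. Since $d\,C^d=o(B)$, the lemma follows. ∎

## References

[BG] J. Bourgain, A. Gamburd, *Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$*, Ann. of Math. 167 (2008).

[BGGT] E. Breuillard, B. Green, R. Guralnick, T. Tao, *Expansion in finite simple groups of Lie type*, J. Eur. Math. Soc. 17 (2015).

[Bo1] M. Borovoi, *The Brauer–Manin obstructions for homogeneous spaces with connected or abelian stabilizer*, J. reine angew. Math. 473 (1996).

[Bo2] M. Borovoi, *On the unramified Brauer group of a homogeneous space*, arXiv:1206.1023.

[BR] M. Borovoi, Z. Rudnick, *Hardy–Littlewood varieties and semisimple groups*, Invent. Math. 119 (1995).

[Br] M. Brion, *On automorphism groups of fiber bundles*, Publ. Mat. Urug. 12 (2011).

[BT] V. Batyrev, Y. Tschinkel, *Manin's conjecture for toric varieties*, J. Algebraic Geom. 7 (1998).

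[Cl] L. Clozel, *Démonstration de la conjecture τ*, Invent. Math. 151 (2003).

[CTS] J.-L. Colliot-Thélène, J.-J. Sansuc, *La descente sur les variétés rationnelles II*, Duke Math. J. 54 (1987).

[CTX] J.-L. Colliot-Thélène, F. Xu, *Brauer–Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms*, Compos. Math. 145 (2009).

[DKSS] Z. Dvir, S. Kopparty, S. Saraf, M. Sudan, *Extensions to the method of multiplicities, with applications to Kakeya sets and mergers*, SIAM J. Comput. 42 (2013).

[DRS] W. Duke, Z. Rudnick, P. Sarnak, *Density of integer points on affine homogeneous varieties*, Duke Math. J. 71 (1993).

[EMO] A. Eskin, S. Mozes, H. Oh, *On uniform exponential growth for linear groups*, Invent. Math. 160 (2005).

[EMS] A. Eskin, S. Mozes, N. Shah, *Unipotent flows and counting lattice points on homogeneous varieties*, Ann. of Math. 143 (1996).

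[FMT] J. Franke, Y. Manin, Y. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989).

[FZ] B. Fu, D.-Q. Zhang, *A characterization of compact complex tori via automorphism groups*, Math. Ann. 357 (2013).

[GMO] A. Gorodnik, F. Maucourant, H. Oh, *Manin's and Peyre's conjectures on rational points and adelic mixing*, Ann. Sci. Éc. Norm. Supér. 41 (2008).

[GO] A. Gorodnik, H. Oh, *Rational points on homogeneous varieties and equidistribution of adelic periods*, Geom. Funct. Anal. 21 (2011).

[Ho] C. Hooley, *On the distribution of the roots of polynomial congruences*, Mathematika 11 (1964).

[HS] D. Harari, A. Skorobogatov, *The Brauer group of torsors and its arithmetic applications*, Ann. Inst. Fourier 53 (2003).

[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[KS] E. Kowalski, K. Soundararajan, *Equidistribution from the Chinese Remainder Theorem*, arXiv:2003.12965.

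[KT] D. Kleinbock, G. Tomanov, *Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).

[Lo] D. Loughran, *Rational points of bounded height and the Weil restriction*, Israel J. Math. 210 (2015).

[No] M. Nori, *On subgroups of $\mathrm{GL}_n(\mathbb F_p)$*, Invent. Math. 88 (1987).

[Pe] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995).

[Ph] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986).

[RT] P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, Proc. SODA (2012).

[Sa] P. Salberger, *Tamagawa measures on universal torsors and points of bounded height on Fano varieties*, Astérisque 251 (1998).

[San] J.-J. Sansuc, *Groupe de Brauer et arithmétique des groupes algébriques linéaires sur un corps de nombres*, J. reine angew. Math. 327 (1981).

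[Sh] N. Shah, *Counting integral matrices with a given characteristic polynomial*, Sankhyā Ser. A 62 (2000).

[STT] J. Shalika, R. Takloo-Bighash, Y. Tschinkel, *Rational points on compactifications of semi-simple groups*, J. Amer. Math. Soc. 20 (2007).

[TTT] R. Takloo-Bighash, S. Tanimoto, Y. Tschinkel, *Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces*, arXiv:2612.37749.
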